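\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
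\newcommand{\p}{\partial}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Capillary Willmore Conjecture]{A Capillary Version of the Willmore Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every contact angle, we determine the least Willmore energy of an embedded capillary annulus in the half-space $\R^3_+$ or in the unit ball $\B^3$. The minimizer is unique up to conformal maps, and it is a rotational minimal annulus in the hemisphere. The same sharp bound holds in every genus when the wetted region has Euler characteristic different from one. As an application, we identify the capillary minimal cone of least density in $\R^4_+$ among those whose link satisfies this condition. The proof combines a capillary canonical family with a degree argument and a rearrangement inequality. It uses neither min-max theory nor a classification by Morse index.

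\medskip
\noindent{\bf Keywords:} Willmore conjecture, capillary surface, canonical family, rearrangement, capillary cone

\noindent{\bf MSC 2020:} 53C42, 53A10, 49Q10, 49Q20
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Willmore energy of a surface $\Si\subset\R^3$ is
\begin{equation}\label{eq-W}
\W(\Si)=\frac14\int_\Si H^2,
\end{equation}
where $H$ is the sum of the principal curvatures. For closed surfaces it is at least $4\pi$, with equality only for round spheres, and an immersion with energy below $8\pi$ is an embedding \cite{LY82}. Willmore \cite{Wil65} conjectured that tori satisfy $\W\geq2\pi^2$. Marques and Neves \cite{MN14} proved this for all surfaces of positive genus, with equality only for conformal images of the Clifford torus.

The first two facts have been extended to surfaces with boundary, by Volkmann \cite{Vol16} in the free boundary case and by Wang, Xia and Zhang \cite{WXZ24} in the capillary case. In particular, by \cite[Theorem 1.3]{WXZ24}, an embedded surface which meets $\p\R^3_+$ at the angle $\theta$ satisfies
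\begin{equation}\label{eq-WXZ}
\W(\Si)\geq2\pi(1-\cos\theta),\quad\text{with equality only for spherical caps.}
\end{equation}
The counterpart of Willmore's conjecture asks for the least energy of a capillary \emph{annulus}. For $\theta=\frac\pi2$ the answer $\pi^2$ follows from \cite{MN14} by reflection. For the other angles reflection produces a crease, and to our knowledge the problem was open.

\subsection{Main Result}
In this paper we solve this problem for all contact angles.

Let $M$ be the half-space $\R^3_+$, the ball $\B^3$, or the hemisphere $\Sp^3_+=\{x\in\Sp^3:x_4>0\}$. A compact, connected, smooth, properly embedded surface $\Si\subset\overline M$ with non-empty boundary divides $M$ into two regions. Let $\Om$ be one of them (the bounded one if $M=\R^3_+$), and let $\nu$ be its outer unit normal along $\Si$. We call $\Si$ a \emph{$\theta$-capillary surface} if $\nu$ makes the angle $\theta$ with the inner normal of $\p M$ along $\p\Si$. Its \emph{wetted region} is $T=\overline\Om\cap\p M$. The three spaces are conformally equivalent, and \eqref{eq-W} is carried from $\R^3_+$ to the other two by conformal invariance; see Section \ref{Sec-2-1}.

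Put $F(r)=r\sqrt{1-r^2}$. For $\theta\in(0,\frac\pi2]$ and $k\in[0,\frac12]$, define $0\leq a(k)\leq\frac1{\sqrt2}\leq b(k)\leq1$ by
\[
F(a(k))=k,\qquad F(b(k))=\min\Big\{\frac k{\sin\theta},\frac12\Big\},
\]
and set
\begin{equation}\label{eq-Psi}
\Psi(k)=\frac{\pi k}2+\int_{a(k)}^{b(k)}\sqrt{1-\frac{k^2}{F(r)^2}}\rd r-b(k)\cos\theta,
\qquad
\beta(\theta)=4\pi\min_{[0,1/2]}\Psi .
\end{equation}
We show in Section \ref{Sec-2-2} that $\beta(\theta)$ is the Willmore energy of a rotational $\theta$-capillary minimal annulus $\A_\theta\subset\overline{\Sp^3_+}$. The surface $\A_{\pi/2}$ is half of the Clifford torus, and $\beta(\frac\pi2)=\pi^2$. For $\theta\in(\frac\pi2,\pi)$ we put
\[
\A_\theta=\A_{\pi-\theta},\qquad \beta(\theta)=\beta(\pi-\theta)-4\pi\cos\theta .
\]

\begin{theorem}\label{Thm-main}
Let $\theta\in(0,\pi)$, and let $\Si$ be a $\theta$-capillary surface in $\R^3_+$, $\B^3$ or $\Sp^3_+$. Suppose that $\Si$ is an annulus or, more generally, that $\chi(T)\neq1$. Then
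\[
\W(\Si)\geq\beta(\theta).
\]
Equality holds if and only if $\Si$ is the image of $\A_\theta$ under a conformal diffeomorphism of the ambient spaces.
\end{theorem}

In the half-space the optimal drop is a ring lying on the plane if $\theta<\frac\pi2$, and an arch standing on two disks if $\theta>\frac\pi2$.

The hypothesis $\chi(T)\neq1$ says that the wet and the dry part of $\p M$ have different numbers of components. It holds, whatever the genus, if $\Si$ has an even number of boundary curves, or if $T$ is connected and not a disk. Spherical caps show that it cannot simply be dropped. We expect the inequality to hold also for surfaces other than disks with $\chi(T)=1$, such as a torus with one hole, but we do not prove this.

Capillary minimal surfaces in $\Sp^3_+$ are the links of capillary minimal cones in $\R^4_+$, and their free energy $|\Si|-\cos\theta|T|$ is a constant multiple of the density of the cone. Zhu \cite[Question 1.1]{Zhu25} asked which of them has the least energy after the half-equator. Theorem \ref{Thm-main} answers this within the class $\chi(T)\neq1$.

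\begin{corollary}\label{Cor-cone}
Let $\Si\subset\overline{\Sp^3_+}$ be a $\theta$-capillary minimal surface with $\chi(T)\neq1$. Then
\[
|\Si|-\cos\theta|T|\geq\beta(\theta),
\]
with equality if and only if $\Si$ is congruent to $\A_\theta$.
\end{corollary}

We also obtain a gap above the area estimate $2|\Si|-\cos\theta|T|\geq2\pi(1-\cos\theta)$ of \cite[Theorem 1.4]{WXZ24}, and a statement for immersions.

\begin{corollary}\label{Cor-ball}
\begin{enumerate}
\item A $\theta$-capillary minimal surface in $\B^3$ with $\chi(T)\neq1$ satisfies $2|\Si|-\cos\theta|T|\geq\beta(\theta)>2\pi(1-\cos\theta)$.
\item Let $\theta\in[\frac\pi2,\pi)$. Then $\W\geq\beta(\theta)$ for every $\theta$-capillary immersion of an annulus into $\overline{\R^3_+}$ whose boundary has non-negative winding numbers, in the sense of \cite[Section 3.1]{WXZ24}.
\end{enumerate}
\end{corollary}

The proof of Theorem \ref{Thm-main} has three steps. First, we attach to $\Si$ a four-parameter family of regions in $\Sp^3_+$ whose free energy is at most $\W(\Si)$. Its boundary consists of spherical caps and has degree $\pm(\chi(T)-1)$. Second, we prove a sharp mountain pass inequality in one eighth of the hemisphere: the sets there of free energy less than $\beta(\theta)/8$ are either ``small'' or ``large''. Third, we use the degree to find a member of the family from which one can extract a subset of that eighth which is neither small nor large, and which carries at most one eighth of the energy. The last two steps take the place of min-max theory.

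We close by describing the earlier work on which we draw. Ros \cite{Ros99} bounded the area of parallel surfaces by the Willmore energy, and proved Willmore's conjecture for antipodally symmetric tori by means of an isoperimetric inequality. The canonical family, its boundary blow-up and the use of its degree are due to Marques and Neves \cite{MN14}. A free boundary version was constructed by Ko and Shao \cite{KS26}. Capillary parallel surfaces appear in \cite{JWXZ22}, and their description by Zermelo navigation is due to Wang and Xia \cite{WX24}; we use different navigation data. Bounding a multi-parameter family from below by cutting the space into cells is an idea of Gromov \cite{Gro03} and Guth \cite{Gut09}.

The cone over $\A_\theta$ is the cone $\mathbf C_{3,1,\theta}$ of Firester, Tsiamis and Wang \cite{FTW26}. Uniqueness results for minimal annuli in spherical caps are proved in \cite{NZ25,PZ26}. Zhu \cite{Zhu25} showed that capillary minimal surfaces in $\Sp^3_+$ maximize the free energy in their conformal orbit. He also proved an analogue of Urbano's index theorem \cite{Urb90}, a key step in \cite{MN14}, for $0\leq\cos\theta<\frac25$ and under a sign condition on the boundary curvature. We do not need these classification results.

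\subsection{Organization of the Paper}
In Section \ref{Sec-2} we pass to the hemisphere and construct $\A_\theta$. Section \ref{Sec-3} contains the mountain pass inequality, Section \ref{Sec-4} the canonical family, and Section \ref{Sec-5} the degree argument. The main results are proved in Section \ref{Sec-6}.

\section{Willmore Energy in the Hemisphere}\label{Sec-2}

\subsection{Set-ups}\label{Sec-2-1}
For a $\theta$-capillary surface in $\R^3_+$, the geodesic curvature of $\p\Si$ in $\Si$ is $\cos\theta$ times its geodesic curvature in $T$. The Gauss--Bonnet theorem gives
\[
\W(\Si)=\frac12\int_\Si|\mathring A|^2+2\pi\chi(\Si)-2\pi\cos\theta\,\chi(T).
\]
The right-hand side is conformally invariant, and it defines $\W$ in the other two spaces. Using Gauss--Bonnet again, as in \cite[Section 3]{WXZ24}, one finds
\begin{align}
\W(\Si)&=\frac14\int_\Si H^2+\sin\theta|\p\Si|-\cos\theta|T| &&\text{in }\B^3,\label{eq-W-ball}\\
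\W(\Si)&=\frac14\int_\Si H^2+|\Si|-\cos\theta|T| &&\text{in }\Sp^3_+.\label{eq-W-sphere}
\end{align}
In $\Sp^3_+$, replacing $\Om$ by its complement replaces $\theta$ by $\pi-\theta$, $\chi(T)$ by $2-\chi(T)$, and $\W$ by $\W+4\pi\cos\theta$. It is therefore enough to work in $\Sp^3_+$ with $\theta\in(0,\frac\pi2]$, and we do so from now on. We write
\[
c=\cos\theta\in[0,1),\qquad s=\sin\theta,\qquad \ell=\frac\pi2,\qquad\beta=\beta(\theta),\qquad \Sp^2=\p\Sp^3_+\subset\R^3 .
\]
The group $O(3)$ acts on the first three coordinates. The vector field $X=\nabla x_4=E_4-x_4x$ satisfies $|X|\leq1$ and $\nabla X=-x_4\,\mathrm{Id}$.

Let $O=\{x\in\Sp^3:x_1,x_2,x_3,x_4>0\}$, and let $D$ be $\Sp^3_+$ or $O$. The \emph{free energy} of $u\in BV(D;[0,1])$ is
\begin{equation}\label{eq-E}
\E(u;D)=\int_D|Du|-c\int_{\p D\cap\Sp^2}u=\int_D\big(|Du|+cX\cdot Du\big)-3c\int_Dx_4u .
\end{equation}
We omit $D$ if $D=\Sp^3_+$, and we identify sets with their indicator functions. The second expression shows that $\E$ is lower semicontinuous in $L^1$ and that its sublevel sets are compact in $L^1$. We refer to \cite{AFP00} for traces and slicing of $BV$ functions.

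We use the coordinates
\[
x=(\rho\cos\phi,\rho\sin\phi,r\cos\zeta,r\sin\zeta),\qquad\rho=\sqrt{1-r^2}.
\]
Then $\Sp^3_+=\{0<\zeta<\pi\}$ and $O=\{0<r<1,\ 0<\phi,\zeta<\ell\}$. The volume element is $\mathrm dV=r\rd r\rd\phi\rd\zeta$, the area element of $\Sp^2$ is $\mathrm dr\rd\phi$, and
\begin{equation}\label{eq-coord}
|\nabla u|\rd V=\sqrt{F^2u_r^2+\frac{r^2}{\rho^2}u_\phi^2+u_\zeta^2}\ \rd r\rd\phi\rd\zeta .
\end{equation}

\subsection{The Rotational Annulus}\label{Sec-2-2}
The function $\Psi$ is continuous on $[0,\frac12]$. When we differentiate it the boundary terms vanish, so that
\[
\Psi'(k)=\ell-\tau(k),\qquad \tau(k)=\int_{a(k)}^{b(k)}\frac{k\rd r}{F\sqrt{F^2-k^2}} .
\]

\begin{lemma}\label{Lem-k}
The function $\Psi$ has a unique minimum point $k_\theta$. If $c=0$, then $k_\theta=\frac12$. If $c>0$, then $0<k_\theta<\frac s2$ and $\tau(k_\theta)=\ell$.
\end{lemma}

\begin{proof}
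Let $0<k<\frac12$ and $\lambda=\sqrt{1-4k^2}/(2k)$. Substitute $\frac{1-2r^2}{2F(r)}=\lambda\cos\xi$ with $\xi\in[0,\pi]$. Then
\[
1-\frac{k^2}{F^2}=\frac{\lambda^2\sin^2\xi}{1+\lambda^2},\qquad\frac{k\rd r}{F\sqrt{F^2-k^2}}=\rho\rd\xi,
\]
and $\xi\mapsto\pi-\xi$ exchanges $r$ and $\rho$. Define $\xi_0\in[0,\ell]$ by $\sin\xi_0=\min\{1,c\sqrt{1+\lambda^{-2}}\}$. We obtain
\[
\tau-\ell=\int_0^\ell g\rd\xi,\qquad g=r\one_{\{\xi>\xi_0\}}-(1-\rho).
\]
Note that $g<0$ on $(0,\xi_0)$ and $g>0$ on $(\xi_0,\ell)$. If $c=0$, then $\tau>\ell$ and $\Psi$ is strictly decreasing.

Let $c>0$. For $k\geq\frac s2$ we have $\xi_0=\ell$, so $\tau<\ell$. On $(0,\ell)$ we have $1-\rho\leq2F^2=\frac12(1+\lambda^2\cos^2\xi)^{-1}$, and therefore
\[
\tau-\ell\geq k\int_{1/\sqrt2}^{b(k)}\frac{\mathrm dr}{F^2}-\frac{\pi k}2 .
\]
This is positive for small $k$, because $b(k)\to1$.

It remains to show that $\tau-\ell$ has only one zero. Put $y=\rho^2-r^2$, which is positive on $(0,\ell)$. At fixed $\xi$ we have $\lambda\p_\lambda\rho=r^2\rho y$ and $\lambda\p_\lambda r=-r\rho^2y$, and $\xi_0$ decreases with $\lambda$. Since $r^2>\rho(1-\rho)$ and $\rho^2y$ decreases with $\xi$,
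\[
\lambda\frac{\mathrm d\tau}{\mathrm d\lambda}\geq\int_0^\ell\rho y\big(r^2-r\rho\one_{\{\xi>\xi_0\}}\big)\rd\xi
>-\int_0^\ell\rho^2y\,g\rd\xi\geq(\rho^2y)(\xi_0)\,(\ell-\tau).
\]
Thus the derivative is positive at every zero of $\tau-\ell$, and the lemma follows.
\end{proof}

If $c=0$, put $h_\theta\equiv\frac1{\sqrt2}$. If $c>0$, then $\tau(k_\theta)=\ell$ means that the equation
\begin{equation}\label{eq-ODE}
\frac{F(h)^2}{\sqrt{F(h)^2+h'^2}}=k_\theta
\end{equation}
has a decreasing solution $h_\theta$ on $[0,\ell]$ with $h_\theta(0)=b(k_\theta)$ and $h_\theta(\ell)=a(k_\theta)$. Extend it by $h_\theta(\pi-\zeta)=h_\theta(\zeta)$ and define
\[
\A_\theta=\{r=h_\theta(\zeta)\},\qquad\text{bounding the region }\{r<h_\theta(\zeta)\}.
\]
Equation \eqref{eq-ODE} is the first integral of the area functional $\int\sqrt{F(h)^2+h'^2}$, so $\A_\theta$ is minimal. Along its boundary $\nu_4=\sqrt{1-k_\theta^2/F(b(k_\theta))^2}=c$. By \eqref{eq-ODE},
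\[
\sqrt{F^2+h_\theta'^2}=k_\theta+\sqrt{1-k_\theta^2/F^2}\,|h_\theta'|,
\]
so that $\W(\A_\theta)=4\pi\Psi(k_\theta)=\beta$. From \eqref{eq-WXZ} and $\Psi(0)=1-c$ we get
\begin{equation}\label{eq-beta}
2\pi(1-c)<\beta<4\pi(1-c).
\end{equation}

\section{A Mountain Pass Inequality in the Orthant}\label{Sec-3}

This section is devoted to the following result.

\begin{proposition}\label{Prop-pass}
There is a continuous function $\Lambda:L^1(O)\to\R$ with $\Lambda(0)<0<\Lambda(1)$ and the following property. Let $G\subset O$ be a set of finite perimeter with $\Lambda(G)=0$ and $\E(G;O)\leq\beta/8$. Then
\begin{enumerate}
\item $\E(G;O)=\beta/8$;
\item $\spt D\one_G$ contains a non-empty open subset of $\sigma(\A_\theta)$, where $\sigma$ is a permutation of the coordinates which fixes $x_4$ if $c>0$.
\end{enumerate}
\end{proposition}

We will rearrange $G$ into a subgraph $\{r<R(\phi,\zeta)\}$, average $R$ over $\phi$, and solve the resulting problem in one variable. We begin with the last two steps.

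\subsection{An Averaging Inequality}
Let $R:(0,\ell)\to[0,1]$ be such that $\sqrt{1-R^2}$ has bounded variation. Denote by $\cL(R)$ the length of the graph $\{r=R(\phi)\}$, completed by vertical segments at the jumps, in the metric $F(r)^2\mathrm d\phi^2+\mathrm d\rho^2$. Since $F$ is concave, the next inequality goes against Jensen's, and it depends on the length $\ell=\frac\pi2$ of the interval.

\begin{lemma}\label{Lem-average}
If $\bar R$ is the mean value of $R$, then $\cL(R)\geq\ell F(\bar R)$, with equality only if $R$ is constant.
\end{lemma}

\begin{proof}
Suppose that $R$ is not constant, and let $a<b$ be its essential infimum and supremum. Let $L$ be the affine function which agrees with $F$ at $a$ and $b$. Then $0\leq L\leq F$ on $[a,b]$. By the Cauchy--Schwarz inequality the length element is at least $L\rd\phi+\sqrt{1-L^2/F^2}\,|\mathrm d\rho|$. Hence
\[
\cL(R)\geq\ell L(\bar R)+S,\qquad S=\int_a^b\frac{\sqrt{F^2-L^2}}{1-r^2}\rd r .
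\]
It suffices to prove that $S>\ell\max_{[a,b]}(F-L)$.

Write $a=\sin(\psi-\delta)$ and $b=\sin(\psi+\delta)$, where $0<\delta\leq\min\{\psi,\ell-\psi\}$. Put
\[
C=\cos\delta,\qquad m=\sin\psi,\qquad n=C\tan\psi,\qquad y=\sin\psi\cos\psi .
\]
Then $C\geq\max\{m,\cos\psi\}$ and $n\geq m\geq y$. For $r=\sin(\psi+t)$ with $|t|\leq\delta$, we have
\begin{align}
F-L&=(\cos t-C)\big(\sin(2\psi+t)+n\big),\label{eq-fac1}\\
F^2-L^2&=(r-a)(b-r)\,Q(r),\qquad Q(r)=r^2+2mCr+(n^2-m^2).\label{eq-fac2}
\end{align}
Indeed, the right-hand side of \eqref{eq-fac1} vanishes at $t=\pm\delta$. Expanded, it equals $F$ minus an affine function of $r$ with constant term $ab\tan\psi$. For $a>0$, \eqref{eq-fac2} follows by comparing the coefficients of $r^4$, $r^3$ and $r^0$, since $a+b=2mC$ and $ab\tan^2\psi=n^2-m^2$. For $a=0$ it follows by continuity.

We first estimate $F-L$. Let $z=|\sin\frac t2|/\sin\frac\delta2\in[0,1]$. Then $\cos t-C=(1-C)(1-z^2)$ and $|\sin t|\leq\delta z$. The bound on $\delta$ gives $\delta|\cos2\psi|\leq y\leq\frac13(n+2y)$. Therefore
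\begin{equation}\label{eq-upper}
F-L\leq(1-C)(n+2y)(1-z^2)\Big(1+\frac z3\Big)\leq\frac{37}{36}(1-C)(n+2y).
\end{equation}

Next we estimate $S$. We use the elementary integrals
\[
\int_a^b\frac{\sqrt{(r-a)(b-r)}}{1\mp r}\rd r=\pi(1\pm m)(1-C),\quad
\int_a^b\sqrt{(r-a)(b-r)}\rd r=\frac\pi2(1-C^2)\cos^2\psi .
\]
They show that $\frac{\sqrt{(r-a)(b-r)}}{\pi(1-C)(1-r^2)}\rd r$ is a probability measure on $[a,b]$, whose mean $\langle\cdot\rangle$ satisfies
\[
\langle r\rangle=m,\qquad\langle r^2\rangle=m^2+\tfrac12(1-C)\cos^2\psi\leq\tfrac54m^2 .
\]
The last inequality uses $C\geq\cos\psi$. H\"older's inequality gives $\langle\sqrt r\rangle^2\geq\langle r\rangle^3/\langle r^2\rangle\geq\frac45m$. By Minkowski's inequality and then Cauchy--Schwarz,
\[
\langle\sqrt Q\rangle^2\geq\langle r\rangle^2+2mC\langle\sqrt r\rangle^2+n^2-m^2\geq n^2+\tfrac85y^2\geq\tfrac27(n+2y)^2 .
\]
So $S\geq\pi\sqrt{2/7}\,(1-C)(n+2y)$. Since $\sqrt{2/7}>\frac{37}{72}$, comparison with \eqref{eq-upper} completes the proof.
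\end{proof}

\subsection{Rotational Sets}
A \emph{profile} is a non-increasing function $h:(0,\ell)\to[0,1]$. Profiles carry the $L^1$ distance. We write $Dh=h'\rd\zeta+D^sh$ and put
\[
\mathrm e(h)=\int_0^\ell\sqrt{F(h)^2+h'^2}\rd\zeta+|D^sh|(0,\ell)-c\,h(0+),\qquad w=\min\Psi=\frac\beta{4\pi}.
\]

\begin{lemma}\label{Lem-profile}
There are closed sets of profiles $\cR_-\ni0$ and $\cR_+\ni1$ such that
\[
\{\mathrm e\leq w\}\subset\cR_-\cup\cR_+,\qquad\cR_-\cap\cR_+\subset\{h_\theta\}.
\]
\end{lemma}

\begin{proof}
We have $\mathrm e(h)=\cJ(h)+(1-c)h(0+)-h(\ell-)$, where $\cJ(h)=\int_0^\ell(\sqrt{F(h)^2+h'^2}+h')$. The functional $\cJ$ is lower semicontinuous, since it is the supremum of $\int g_1F(h)\rd\zeta+\int g_2\rd Dh$ over $g_1,g_2\in C_c^1(0,\ell)$ with $g_1^2+(g_2-1)^2\leq1$. So are $h(0+)$ and $-h(\ell-)$.

Call $k\in[0,\frac12]$ admissible for $h$ if $a(k)\leq h\leq b(k)$. Define
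\begin{align*}
\cR_-&=\{h:\ \cJ(h)+(1-c)h(0+)-a(k)\leq w\text{ for some admissible }k\},\\
\cR_+&=\{h:\ \cJ(h)+(1-c)b(k)-h(\ell-)\leq w\text{ for some admissible }k\}.
\end{align*}
These sets are closed, and $k=0$ shows that $0\in\cR_-$ and $1\in\cR_+$.

The intervals $[a(k),b(k)]$ shrink continuously from $[0,1]$ to a point. Hence in both definitions we may take the largest admissible $k$, and for this $k$ we have $h(\ell-)=a(k)$ or $h(0+)=b(k)$. This gives the first inclusion. It also shows that every $h\in\cR_-\cap\cR_+$ satisfies
\[
\cJ(h)+(1-c)b(k)-a(k)\leq w .
\]
On the other hand $F(h)\geq k$, so that $\sqrt{F^2+h'^2}\geq k+\sqrt{1-k^2/F^2}\,|h'|$. Consequently
\[
\cJ(h)\geq k\ell-\int_0^\ell\Big(1-\sqrt{1-\tfrac{k^2}{F(h)^2}}\Big)|h'|\rd\zeta
\geq k\ell-\int_{a(k)}^{b(k)}\Big(1-\sqrt{1-\tfrac{k^2}{F^2}}\Big)\rd r .
\]
Together these give $\Psi(k)\leq w$. Thus $k=k_\theta$, and equality holds throughout. It follows that $h$ is absolutely continuous, runs from $b(k_\theta)$ to $a(k_\theta)$, and solves \eqref{eq-ODE}. By Lemma \ref{Lem-k}, $h=h_\theta$.
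\end{proof}

\subsection{Rearrangements}
For $1\leq i<j\leq4$, the orbits of $x_i\p_j-x_j\p_i$ foliate $O$ by quarter circles, which start on the face $\{x_j=0\}$. Let $\cS_{ij}G$ be obtained by replacing the intersection of $G$ with each orbit by the initial arc of the same length. The map $\cS_{ij}$ does not increase $L^1$ distances. Let $\sigma_{ij}$ be the reflection which exchanges $x_i$ and $x_j$.

\begin{lemma}\label{Lem-rearr}
We have $\E(\cS_{ij}G;O)\leq\E(G;O)$. If equality holds, then
\[
\spt D\one_{\cS_{ij}G}\subset\spt D\one_G\cup\sigma_{ij}(\spt D\one_G)\cup\{x_i=x_j\}.
\]
If equality holds, $j=4$ and $c>0$, then $\cS_{ij}G=G$.
\end{lemma}

\begin{proof}
We follow the usual proof of Steiner's inequality. The metric of $O$ is a warped product $g_B+q(y)^2\mathrm d\alpha^2$, where $y\in B$ labels the orbits and $\alpha\in(0,\ell)$. Let $m(y)=\int\one_G\rd\alpha$, and let $N(y)$ be the number of jumps of $\one_G$ on the orbit. The relative perimeter of $G$ is the total variation of $(qD_y\one_G,|D_\alpha\one_G|)$. It is at least the total variation of the push-forward $(qDm,N\rd y)$ on $B$. For the subgraph $\cS_{ij}G$, the relative perimeter equals the total variation of $(qDm,\one_{\{0<m<\ell\}}\rd y)$. Since $N\geq\one_{\{0<m<\ell\}}$, the perimeter does not increase.

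If $j<4$, the areas of the slices $G\cap\{x_4=t\}$ are preserved, and hence so is the wetted area. If $j=4$, the new trace on $\Sp^2$ is $\one_{\{m>0\}}$, which is at least the old trace. As $c\geq0$, the inequality follows.

In the case of equality $N\leq1$ almost everywhere, so $G$ meets almost every orbit in an initial or a final arc. Then $\cS_{ij}G$ equals $G\cup\sigma_{ij}G$ on $\{x_j<x_i\}$ and $G\cap\sigma_{ij}G$ on $\{x_j>x_i\}$. This proves the inclusion. If $j=4$ and $c>0$, the traces must also agree, so the arcs are initial arcs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-pass}]
Let $\mathcal G$ be the compact family of sets with $\E(G;O)\leq\beta/8=\ell w$. Let $\cS:\mathcal G\to\mathcal G$ be the composition of the six maps $\cS_{ij}$, in a fixed order. Each $\cS_{ij}$ strictly decreases $\int_G\sum_kkx_k^2$ unless it fixes $G$. Hence every subsequential limit $G^*$ of the sequence $\cS^nG$ is fixed by all $\cS_{ij}$. Since $\cS$ does not increase distances, the whole sequence converges to $G^*$, and the map $G\mapsto G^*$ is continuous. Moreover $\E(G^*;O)\leq\E(G;O)$.

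We have $(x_i\p_j-x_j\p_i)\one_{G^*}\leq0$ for $i<j$, in the sense of distributions. Since
\[
\sum_{i\leq2<j}x_ix_j(x_i\p_j-x_j\p_i)=r\rho^2\p_r,\qquad x_3\p_4-x_4\p_3=\p_\zeta,
\]
it follows that $G^*=\{r<R(\phi,\zeta)\}$, with $R$ non-increasing in $\zeta$. The mean of $R$ over $\phi$ is a profile $h=h_G$, and it depends continuously on $G$.

The wetted area of $G^*$ is $\ell h(0+)$. We apply \eqref{eq-coord} to $\one_{G^*}$ and push forward to the $\zeta$-axis. The total variation of the first two components becomes $\cL(R(\cdot,\zeta))\rd\zeta$, and the third component becomes $\ell Dh$. The triangle inequality and Lemma \ref{Lem-average} yield
\begin{equation}\label{eq-chain}
\ell w\geq\E(G^*;O)\geq\int_0^\ell\sqrt{\cL(R(\cdot,\zeta))^2+\ell^2h'^2}\rd\zeta+\ell|D^sh|(0,\ell)-c\ell h(0+)\geq\ell\,\mathrm e(h).
\end{equation}
In particular $h_G\in\cR_-\cup\cR_+$. Define
\[
\Lambda(G)=\dist(h_G,\cR_-)-\dist(h_G,\cR_+)\qquad\text{for }G\in\mathcal G,
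\]
and extend $\Lambda$ to $L^1(O)$ by Tietze's theorem. Both $\emptyset$ and $O$ belong to $\mathcal G$, and $\Lambda(0)<0<\Lambda(1)$ by Lemma \ref{Lem-profile}.

Let $G\in\mathcal G$ with $\Lambda(G)=0$. Then $h_G=h_\theta$, and $\mathrm e(h_\theta)=w$. So equality holds in \eqref{eq-chain}, which proves (1). By Lemma \ref{Lem-average}, $R$ does not depend on $\phi$, and therefore $\spt D\one_{G^*}=\A_\theta\cap O$. Equality also holds in each of the successive rearrangements. By Lemma \ref{Lem-rearr}, all the sets $\spt D\one_{\cS^nG}$ lie in the relatively closed set
\[
\bigcup_\sigma\sigma(\spt D\one_G)\ \cup\ \bigcup_{i<j}\{x_i=x_j\},
\]
where $\sigma$ runs over the permutations allowed in (2). Hence so does $\A_\theta\cap O$. One of these finitely many closed sets has interior points in $\A_\theta$, and it is not a great sphere. This proves (2).
\end{proof}

\section{The Capillary Canonical Family}\label{Sec-4}

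\subsection{Set-ups}
For $x,y\in\Sp^3$, let $d(y,x)$ be the least time needed to go from $y$ to $x$ along a path with $|\dot x+cX|\leq1$. Since $|cX|<1$, this is the (non-symmetric) distance of a Finsler metric, whose dual norm is $|\xi|-cX\cdot\xi$. We use standard facts about Finsler distance functions, for which see \cite{She01}. The unit speed geodesics, together with their unit covectors $\nu$, solve
\begin{equation}\label{eq-geod}
\dot x=\nu-cX,\qquad\dot\nu=-fx,\qquad f:=1-c\nu_4>0 .
\end{equation}
Indeed, $\nabla X$ is a multiple of the identity, so Hamilton's equations say that $\nu$ is parallel. From \eqref{eq-geod} we compute
\begin{equation}\label{eq-height}
\dot f=cx_4f,\qquad\frac{\mathrm d}{\mathrm dt}\frac{x_4}f=\frac{\nu_4-c}f,\qquad\frac{\mathrm d^2}{\mathrm dt^2}\frac{x_4}f=-s^2\frac{x_4}f .
\end{equation}
Thus a geodesic which leaves $\overline{\Sp^3_+}$ returns after exactly the time $\pi/s$. Inside $\Sp^2$ one can travel with speed $s$, and so join any two points in time at most $\pi/s$. It follows that any two points of $\overline{\Sp^3_+}$ are joined by a minimizing geodesic which stays in $\overline{\Sp^3_+}$.

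The regions bounded by $\theta$-capillary spherical caps are
\[
C(p,\tau)=\{x\in\Sp^3_+:\ x\cdot p>\cos\tau+x_4\cot\theta\sin\tau\},\qquad p\in\Sp^2,\ 0<\tau<\pi .
\]
We put $C(p,\tau)=\emptyset$ for $\tau\leq0$ and $C(p,\tau)=\Sp^3_+$ for $\tau\geq\pi$, and call all these sets \emph{caps}. They are parametrized by the unit sphere $\bS\subset\R\times\R^3$:
\[
C_y=C(p,\tau)\qquad\text{for }y=(y_0,y')=(-\cos\tau,\,p\sin\tau),\quad0\leq\tau\leq\pi .
\]
By \eqref{eq-W-sphere}, all caps satisfy $\E(C_y)\leq2\pi(1-c)$.

The equation $x\cdot p=\cos\tau+x_4\cot\theta\sin\tau$ defines a smooth function $\tau:\Sp^3\setminus\{\pm p\}\to(0,\pi)$. Differentiation gives $\nabla\tau=s\nu/f$, where $\nu$ is the unit normal of the level set. So $\nabla\tau/s$ has dual norm one. The characteristics of $\tau$ are minimizing geodesics from $p$ to $-p$, and by \eqref{eq-height} they do not cross $\Sp^2$. Hence
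\begin{equation}\label{eq-capdist}
d(p,x)=\frac{\tau(x)}s,\qquad d(x,-p)=\frac{\pi-\tau(x)}s .
\end{equation}

\subsection{A Heintze--Karcher-Type Inequality}
Let $\Si\subset\overline{\Sp^3_+}$ be a $\theta$-capillary surface. Let $\Om$ be its region and $\Om'$ the other one. Define on $\overline{\Sp^3_+}$
\[
\varrho(x)=d(\overline\Om,x)-d(x,\overline{\Om'}),\qquad\Om_t=\{x\in\Sp^3_+:\varrho(x)<t\}.
\]
For the cap $C(p,\tau)$ we have $\varrho=d(p,\cdot)-\tau/s$. In general $\nabla\varrho$ has dual norm one almost everywhere. So the level sets of $\varrho$ are null sets, and \eqref{eq-E} and the coarea formula give
\begin{equation}\label{eq-coarea}
\E(\Om_t)=\frac{\mathrm d}{\mathrm dt}|\Om_t|-3c\int_{\Om_t}x_4\qquad\text{for a.e. }t .
\end{equation}

For $y\in\Si\setminus\p\Si$, let $\gamma_y$ be the geodesic with initial data $(y,\nu(y))$. Let $I(y)$ be the interval of those $t$ for which $\varrho(\gamma_y(t))=t$ and $\gamma_y$ stays in $\Sp^3_+$ between the times $0$ and $t$. The contact angle enters through the following lemma.

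\begin{lemma}\label{Lem-cover}
Every $x\in\Sp^3_+$ has the form $\gamma_y(t)$ with $y\in\Si\setminus\p\Si$ and $t\in I(y)$.
\end{lemma}

\begin{proof}
Let $x\in\Om'$, and take a minimizing geodesic in $\overline{\Sp^3_+}$ from $\overline\Om$ to $x$. It starts at some $y\in\Si$, with a unit covector $\xi$ in the outer normal cone of $\overline\Om$. Suppose that $y\in\p\Si$. Then $\xi$ is a non-negative combination of $\nu(y)$ and $-E_4$, so $\xi_4\leq c$. Since $x_4\geq0$ along the geodesic, \eqref{eq-height} forces $\xi_4=c$ and $x_4\equiv0$, a contradiction. So $y\notin\p\Si$ and $\xi=\nu(y)$. By \eqref{eq-height} again, the geodesic does not touch $\Sp^2$.

For $x\in\Om$ we use a minimizing geodesic from $x$ to $\overline{\Om'}$. If it ended on $\p\Si$, its final covector would be a non-negative combination of $\nu$ and $E_4$. Then $\xi_4\geq c$, and we reach the same contradiction.
\end{proof}

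\begin{proposition}\label{Prop-HK}
For every $t\in\R$ we have $\E(\Om_t)\leq\W(\Si)$.
\end{proposition}

\begin{proof}
In the interior of $I(y)$ there are no focal points, and $y\mapsto\gamma_y(t)$ locally parametrizes a surface with unit normal $\nu$. Let $J$, $A$ and $H$ be its area Jacobian, second fundamental form and mean curvature, and write $H_0=H|_{t=0}$. This surface moves with normal velocity $f$ and tangential velocity $-cX^\top$. Therefore $\dot J=J(H+2cx_4)$, and
\[
\dot H=-\Delta f-(|A|^2+2)f-cX\cdot\nabla H=-|A|^2-cx_4H-2f .
\]
Here we used $\Delta\nu_4=X\cdot\nabla H-|A|^2\nu_4-Hx_4$. It follows that
\begin{equation}\label{eq-evol}
\frac{\mathrm d}{\mathrm dt}(fJ)=fJ(H+3cx_4),\qquad
\frac{\mathrm d}{\mathrm dt}(JH^2)=-4fJH-2JH|\mathring A|^2 .
\end{equation}

The map $(y,t)\mapsto\gamma_y(t)$, $t\in I(y)$, has Jacobian $fJ$. By Lemma \ref{Lem-cover} it covers $\Sp^3_+$, and a point where $\varrho$ is differentiable has only one preimage. So $\frac{\mathrm d}{\mathrm dt}|\Om_t|=\int_{\{y:\,t\in I(y)\}}fJ$ for a.e. $t$. Let $t_y$ be the point of $\overline{I(y)}$ nearest to $t$. From \eqref{eq-coarea} and the first identity in \eqref{eq-evol} we obtain
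\begin{equation}\label{eq-rays}
\E(\Om_t)\leq\E(\Om_{t'})+\int_\Si\int_{t'_y}^{t_y}fJH\rd t\rd y
\end{equation}
for $t'=0$ and for a.e. $t'$ between $0$ and $t$. This holds first for a.e. $t$, and then for every $t$ by lower semicontinuity.

Fix $y$ and suppose that $H_0\geq0$; the other case is symmetric. Since $\dot H<0$ wherever $H=0$, the function $H$ is positive for $t<0$ and changes sign at most once. If $t_y\leq0$, put $\tau=0$. Otherwise let $\tau$ be the largest time in $[0,t_y]$ up to which $H\geq0$. The second identity in \eqref{eq-evol} gives
\begin{equation}\label{eq-deficit}
\int_0^{t_y}fJH\leq\int_0^\tau fJH=\frac14H_0^2-\frac14(JH^2)(\tau)-\frac12\int_0^\tau JH|\mathring A|^2\leq\frac14H_0^2 .
\end{equation}
Now \eqref{eq-rays} with $t'=0$ and \eqref{eq-W-sphere} complete the proof.
\end{proof}

We record a consequence of this proof. By \eqref{eq-evol}, \eqref{eq-deficit} and Gronwall's lemma, $J\leq C(1+H_0^2)$ on $I(y)$. Where $tH>0$ we also have $JH^2\leq H_0^2$, and hence $fJ|H|\leq C(1+H_0^2)$. So, for $t$ and $t'$ as in \eqref{eq-rays},
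\begin{equation}\label{eq-Lip}
\E(\Om_t)\leq\E(\Om_{t'})+C|t-t'|,\qquad C=C(\theta,\W(\Si)).
\end{equation}

\subsection{The Family and Its Boundary}
For $v\in\R^4$ with $|v|<1$, consider the conformal map
\[
\Phi_v(x)=\frac{1-|v|^2}{|x-v|^2}(x-v)-v
\]
of $\Sp^3$. It preserves $\Sp^3_+$ if $v\in\B^3\subset\R^3$. For such $v$ let $\Si_v=\Phi_v(\Si)$, let $\varrho_v$ be the signed distance function of the region $\Phi_v(\Om)$, and put
\[
\Om_{v,t}=\{\varrho_v<t\},\qquad(v,t)\in\B^3\times\R .
\]
This is the \emph{canonical family} of $\Si$. It is continuous in $L^1$, and by Proposition \ref{Prop-HK},
\begin{equation}\label{eq-family}
\E(\Om_{v,t})\leq\W(\Si_v)=\W(\Si).
\end{equation}

Let $v_j\to q\in\Sp^2$. In stereographic coordinates centered at $v_j/|v_j|$, the map $\Phi_{v_j}$ is a dilation whose factor tends to infinity. Along a subsequence, $\Om_{v_j,0}$ therefore converges smoothly, away from $-q$, to one of the following sets:
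\begin{enumerate}
\item[(a)] the whole of $\Sp^3_+$, which is always the case if $q\in T\setminus\p T$;
\item[(b)] the empty set, which is always the case if $q\notin T$;
\item[(c)] a cap $C(p,\tau)$, which in these coordinates is a translate of the tangent wedge of $\Om$ at $q\in\p T$.
\end{enumerate}
In the first two cases $\Si_{v_j}\to\{-q\}$ in the Hausdorff distance. Put $(p,\tau)=(q,\pi)$ in case (a) and $(p,\tau)=(-q,0)$ in case (b). By \eqref{eq-capdist}, in all three cases
\begin{equation}\label{eq-limit}
\varrho_{v_j}\to d(p,\cdot)-\tau/s\qquad\text{uniformly.}
\end{equation}
If $q\in\p T$ and $\bar\nu$ is the outer conormal of $T$ at $q$, then $p\cdot\bar\nu\leq0$ in all three cases.

\begin{proposition}\label{Prop-degree}
For every $\varepsilon>0$ there are a closed topological $4$-ball $\cB\subset\B^3\times\R$ and a continuous map $\Theta:\p\cB\to\bS$ of degree $\pm(\chi(T)-1)$ such that $|\Om_z\triangle C_{\Theta(z)}|<\varepsilon$ for all $z\in\p\cB$.
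\end{proposition}

\begin{proof}
For $|v|$ close to $1$, let $\mathbf p(v)$ be the direction of $-\int_{\Sp^2}\varrho_v\,x$, and let $\mathbf t(v)=\frac\pi2-\frac s{4\pi}\int_{\Sp^2}\varrho_v$. Applied to the limit in \eqref{eq-limit}, these formulas return $p$ and $\tau$. So $\mathbf p$ and $\mathbf t$ are well defined and continuous, and
\[
\sup\big|\varrho_v-d(\mathbf p(v),\cdot)+\mathbf t(v)/s\big|\to0\qquad\text{as }|v|\to1 .
\]
Take $\cB=\{|v|\leq1-\eta\}\times[-t_*,t_*]$ with $t_*$ large and $\eta$ small. On the two ends of this cylinder, $\Om_{v,t}$ is $\emptyset$ or $\Sp^3_+$, and we let $\Theta$ be the corresponding pole of $\bS$. On the lateral boundary we let $\Theta(v,t)$ be the parameter of $C(\mathbf p(v),\mathbf t(v)+st)$. The required estimate then holds, and $\Theta$ is homotopic to the suspension of the map $q\mapsto\mathbf p((1-\eta)q)$ of $\Sp^2$.

To compute the degree of this map, choose a Morse function $\varphi$ on $\Sp^2$ with regular value $0$ and $T=\{\varphi\geq0\}$. The map $Y(q)=\varphi(q)q+\nabla\varphi(q)\in\R^3$ has no zeros, and $p\cdot Y(q)\geq0$ in each of the cases (a), (b), (c). Hence, for small $\eta$, $\mathbf p((1-\eta)q)$ is never opposite to $Y/|Y|$, and the two maps are homotopic. The fixed points of $Y/|Y|$ are the critical points of $\varphi$ in $T$, and their fixed point indices are the indices of $\nabla\varphi$. The theorems of Lefschetz and Poincar\'e--Hopf give $1+\deg(Y/|Y|)=\chi(T)$.
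\end{proof}

The next lemma is needed only for the case of equality.

\begin{lemma}\label{Lem-max}
Suppose that $\E(\Om_{v_j,t_j})\to\W(\Si)>2\pi(1-c)$. Then, along a subsequence, $v_j\to v\in\B^3$ and $t_j\to0$, and $\Si_v$ is minimal.
\end{lemma}

\begin{proof}
The numbers $t_j$ are bounded, so we may assume that $t_j\to t$ and $v_j\to v\in\overline{\B^3}$.

Suppose that $|v|=1$. If $t\neq0$, we average \eqref{eq-Lip} over $t'$ in an interval of length $\varepsilon$ next to $t_j$. By \eqref{eq-coarea} and \eqref{eq-limit}, the average of $\E(\Om_{v_j,t'})$ converges to an average of energies of caps. Thus $\W(\Si)\leq2\pi(1-c)+C\varepsilon$, which is false for small $\varepsilon$. If $t=0$, we use \eqref{eq-Lip} with $t'=0$. The conformal factor of $\Phi_{v_j}$ is $(1-|v_j|^2)/|x-v_j|^2$, so the image of $\Si\cap\{|x-v_j|>R(1-|v_j|)\}$ has area at most $CR^{-2}$. Hence no area concentrates at $-v$, and $\E(\Om_{v_j,0})$ converges to the energy of a cap. This is again a contradiction.

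So $|v|<1$, and $\Si_{v_j}\to\Si_v$ smoothly. The surface $\Si_v$ is not totally umbilical. If it is not minimal, it has an interior point where $H\neq0$ and $\mathring A\neq0$; otherwise $H$ would be locally constant on $\{H\neq0\}$, and $\Si_v$ would be umbilical. Near such a point, the sum of the two terms discarded in \eqref{eq-deficit} has a positive lower bound, independent of $\tau$ and of large $j$. This contradicts the hypothesis, so $\Si_v$ is minimal.

Finally suppose that $t>0$; the case $t<0$ is symmetric. Fix a small disk in the interior of $\Si$ and a small $\tau_0\in(0,t)$. For large $j$ and for $y$ in the image of this disk, we have $\tau_0\in I(y)$. Since $H_0\to0$ and $\dot H\leq-2f-cx_4H$, we get
\[
\int_0^{(t_j)_y}fJH\leq\int_0^{\tau_0}fJH\leq-\kappa
\]
with $\kappa>0$ independent of $j$. Together with \eqref{eq-rays} and \eqref{eq-deficit}, this contradicts the hypothesis.
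\end{proof}

\section{A Balancing Theorem}\label{Sec-5}

\subsection{Set-ups}
Let $\mathcal U=\{u\in C^1(\overline{\Sp^3_+}):0\leq u\leq1\}$, with the $C^1$ topology. Fix $K\geq0$ and put
\[
\E_K(u;D)=\E(u;D)+K\int_Du(1-u).
\]
For $e\in\Sp^2$, let $S_e$ be the unit circle of the plane $e^\perp\subset\R^3$. The half $\{x\cdot e>0\}$ of $\Sp^3_+$ is swept out by the \emph{slices}
\[
\iota_{e,\omega}(r,\zeta)=\rho\,\omega+r\cos\zeta\,e+r\sin\zeta\,E_4,\qquad 0<r<1,\quad0<\zeta<\ell,
\]
where $\omega\in S_e$. The energy density of $u\in\mathcal U$ with respect to $\omega$ is
\[
\epsilon_{u,e}(\omega)=\int_0^\ell\!\!\int_0^1\big(|\nabla u|+Ku(1-u)\big)\circ\iota_{e,\omega}\ r\rd r\rd\zeta-c\int_0^1u(\iota_{e,\omega}(r,0))\rd r .
\]
It is continuous in $(u,e,\omega)$, and
\begin{equation}\label{eq-halves}
\E_K(u)=\int_{S_e}\epsilon_{u,e}+\int_{S_e}\epsilon_{u,-e}.
\end{equation}

A \emph{window} is a map $\gamma:[0,\ell]\to S_e$ which, in an angular coordinate on $S_e$, has the form
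\begin{equation}\label{eq-window}
\gamma(\phi)=\min\big\{\max\{\phi+\phi_0,\phi_1\},\phi_2\big\},\qquad\phi_1\leq\phi_2 .
\end{equation}
Thus $\gamma$ rests, then moves with unit speed, and then rests again. Any of these stages may be absent, and we identify constant windows with points of $S_e$. The pairs $(e,\gamma)$ form a compact set. Each pair defines a $1$-Lipschitz map
\[
\Pi=\Pi_{e,\gamma}:O\to\Sp^3_+,\qquad\Pi(r,\phi,\zeta)=\iota_{e,\gamma(\phi)}(r,\zeta),
\]
and
\begin{equation}\label{eq-pullback}
\int_0^\ell\epsilon_{u,e}(\gamma(\phi))\rd\phi=\E_K(u\circ\Pi;O)+\int_O\big(|\nabla u|\circ\Pi-|\nabla(u\circ\Pi)|\big).
\end{equation}
The last integrand is non-negative.

\begin{definition}
A function $u\in\mathcal U$ is \emph{balanced} if there are $e\in\Sp^2$ and a window $\gamma$ with
\[
\Lambda(u\circ\Pi_{e,\gamma})=0\qquad\text{and}\qquad\int_0^\ell\epsilon_{u,e}(\gamma(\phi))\rd\phi\leq\frac18\E_K(u).
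\]
\end{definition}

The balanced functions form a closed subset of $\mathcal U$.

\begin{theorem}\label{Thm-balance}
Let $\bS\ni y\mapsto U_y\in\mathcal U$ be continuous and $O(3)$-equivariant, with $U_{(-1,0)}=0$ and $U_{(1,0)}=1$. Let $\cB$ be a closed $4$-ball, and let $\cB\ni z\mapsto u_z\in\mathcal U$ be continuous. Suppose that $u_z=U_{\Theta(z)}$ on $\p\cB$, where $\Theta:\p\cB\to\bS$ has non-zero degree. Then some $u_z$ is balanced.
\end{theorem}

\subsection{The Slices of Least Energy}
Write $\lambda_{u,e}(\omega)=\Lambda(u\circ\Pi_{e,\omega})$ for $\omega\in S_e$.

\begin{lemma}\label{Lem-four}
Suppose that $u$ is not balanced and that $\int_{S_e}\epsilon_{u,e}\leq\frac12\E_K(u)$. Then there is an affine function $l$ on $e^\perp$ such that $l\,\lambda_{u,e}>0$ at every minimum point of $\epsilon_{u,e}$.
\end{lemma}

\begin{proof}
Let $m=\min\epsilon_{u,e}$. Then $\ell m\leq\frac18\E_K(u)$, so $\lambda_{u,e}\neq0$ at every minimum point. According to the sign of $\lambda_{u,e}$, the minimum points form two disjoint compact sets $M_+$ and $M_-$.

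Suppose that there are four points, in cyclic order, which belong alternately to $M_+$ and $M_-$. On one of the four arcs between them, say $[\phi_1,\phi_2]$,
\[
\int_{\phi_1}^{\phi_2}(\epsilon_{u,e}-m)\leq\frac14\Big(\frac12\E_K(u)-2\pi m\Big)=\frac18\E_K(u)-\ell m .
\]
Let $\phi_0$ in \eqref{eq-window} increase from $\phi_1-\ell$ to $\phi_2$. This deforms the constant window $\phi_1$ into the constant window $\phi_2$. All these windows rest only at minimum points, so they satisfy
\[
\int_0^\ell\epsilon_{u,e}(\gamma(\phi))\rd\phi\leq\ell m+\int_{\phi_1}^{\phi_2}(\epsilon_{u,e}-m)\leq\frac18\E_K(u).
\]
Since $\Lambda(u\circ\Pi_{e,\gamma})$ changes sign during the deformation, $u$ is balanced, a contradiction.

Hence either one of $M_\pm$ is empty, or the two sets lie in disjoint closed arcs. In both cases $l$ exists.
\end{proof}

\subsection{The Degree Argument}
\begin{proof}[Proof of Theorem \ref{Thm-balance}]
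Suppose that no $u_z$ is balanced. As $\Theta$ is onto, the functions $U_y$ are among the $u_z$. For $\eta>0$ define
\[
\big(\alpha(u,e),\mathbf b(u,e)\big)=\int_{S_e}\lambda_{u,e}(\omega)\big(\eta+\min\epsilon_{u,e}-\epsilon_{u,e}(\omega)\big)_+(1,\omega)\rd\omega\ \in\R\oplus e^\perp .
\]
This is continuous in $(u,e)$ and $O(3)$-equivariant.

We claim that for small $\eta$ it does not vanish at any pair $(u_z,e)$ with $\int_{S_e}\epsilon_{u_z,e}\leq\frac12\E_K(u_z)$. These pairs form a compact set. If the claim were false, we could normalize the weights and let $\eta\to0$. We would get such a pair $(u,e)$ and a probability measure $\mu$ on the minimum set of $\epsilon_{u,e}$ with $\int\lambda_{u,e}(\omega)(1,\omega)\rd\mu=0$. This contradicts Lemma \ref{Lem-four}.

Fix such an $\eta$. Write $\alpha_\pm=\alpha(u,\pm e)$ and $\mathbf b_\pm=\mathbf b(u,\pm e)$, and put
\[
\mathbf s(u,e)=\big(\alpha_++\alpha_-+i(\alpha_+-\alpha_-),\ \mathbf b_+,\ \mathbf b_-\big)\in\mathbb C\oplus e^\perp\oplus e^\perp .
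\]
By \eqref{eq-halves} and the claim, $(z,e)\mapsto\mathbf s(u_z,e)$ is a nowhere vanishing section of the oriented rank six bundle $\mathbb C\oplus T\Sp^2\oplus T\Sp^2$ over $\cB\times\Sp^2$. We show that its boundary values have non-zero relative Euler number, which is a contradiction.

For $(y,e)\in\bS\times\Sp^2$, let $\xi=y_0+i\,y'\cdot e$, and let $y^\perp$ be the projection of $y'$ to $e^\perp$. Then $|\xi|^2+|y^\perp|^2=1$, and $\xi$ identifies the space of $O(3)$-orbits with the closed unit disk $\mathbb D$. The pair $(y,e)$ is fixed by the reflection in any plane containing $y'$ and $e$. By equivariance,
\begin{equation}\label{eq-equiv}
\mathbf s(U_y,e)=\Big(Z(\xi),\ b_+(\xi)\frac{y^\perp}{|y^\perp|},\ b_-(\xi)\frac{y^\perp}{|y^\perp|}\Big)
\end{equation}
for a continuous map $(Z,b_+,b_-):\mathbb D\to(\mathbb C\times\R^2)\setminus\{0\}$ with $b_\pm=0$ on $\p\mathbb D$. Conversely, every such map defines a continuous nowhere vanishing section by \eqref{eq-equiv}. Since $\R^4\setminus\{0\}$ is $2$-connected, two such maps are homotopic through such maps if their first components have the same winding number on $\p\mathbb D$.

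Let $n$ be the winding number of $Z$. Replacing $e$ by $-e$ shows that $Z(\bar\xi)=\overline{Z(\xi)}$. Since $\Lambda(0)<0<\Lambda(1)$, we have $Z(-1)<0<Z(1)$. It follows that $n$ is odd. Let $P(\xi)=\xi^n$ if $n>0$, and $P(\xi)=\bar\xi^{\,|n|}$ if $n<0$. Then \eqref{eq-equiv} is homotopic, through nowhere vanishing sections, to $(P(\xi),y^\perp,0)$, and hence to
\begin{equation}\label{eq-model}
\big(P(y_0+i\,y'\cdot e),\ y^\perp,\ V(e)\big).
\end{equation}
Here $V$ is any tangent vector field on $\Sp^2$ with non-degenerate zeros.

Extend $\Theta$ to a map $\cB\to\R\times\R^3$ and substitute $y=\Theta(z)$ in \eqref{eq-model}. The resulting section over $\cB\times\Sp^2$ vanishes only above the zeros of $V$. The linear isomorphisms $y\mapsto(y_0,y'\cdot e,y^\perp)\in\R^2\oplus T_e\Sp^2$ all have the same orientation. So, up to a common sign, a zero $e$ of $V$ contributes $n\deg\Theta\cdot\operatorname{ind}_eV$. The relative Euler number is
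\[
\pm\,n\deg\Theta\cdot\chi(\Sp^2)\neq0 .\qedhere
\]
\end{proof}

\section{Proof of the Main Results}\label{Sec-6}

\subsection{The Inequality}
We first define a smoothing operator. For small $\delta>0$, let $\mu_\delta$ be a smooth probability measure on $SO(4)$ which is supported in $\{\|R-\mathrm{Id}\|\leq\delta\}$ and invariant under conjugation by $O(4)$. Put
\[
\cM_\delta u=\int u\circ R\circ\Phi_{-\delta E_4}\rd\mu_\delta(R).
\]
The maps $R\circ\Phi_{-\delta E_4}$ send $\overline{\Sp^3_+}$ into $\Sp^3_+$ and are $C\delta$-close to the identity in $C^1$. The operator $\cM_\delta:L^1(\Sp^3_+)\to C^1(\overline{\Sp^3_+})$ is bounded, positive and $O(3)$-equivariant, and it preserves constants.

Let $G\subset\Sp^3_+$ be a set with $\E(G)\leq\beta$. Its perimeter is bounded in terms of $\theta$, so $\|\cM_\delta\one_G-\one_G\|_{L^1}\leq C\delta$. The integrand $|\xi|+cX\cdot\xi$ in \eqref{eq-E} is convex and non-negative, so $\E(\cM_\delta\one_G)\leq\E(G)+C\delta$. With $K=\delta^{-1/2}$ we conclude that
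\begin{equation}\label{eq-smooth}
\E_K(\cM_\delta\one_G)\leq\E(G)+C\sqrt\delta .
\end{equation}

\begin{proof}[Proof of the inequality in Theorem \ref{Thm-main}]
Assume that $\chi(T)\neq1$ and $\W(\Si)\leq\beta$. We show that $\W(\Si)=\beta$. By \eqref{eq-beta} and \eqref{eq-family}, all caps and all members of the canonical family have free energy at most $\beta$.

Fix $\delta$ and let $K=\delta^{-1/2}$. We claim that $\cM_\delta\one_G$ is balanced for some $G$ which is a cap or a member of the canonical family. Put $U_y=\cM_\delta\one_{C_y}$, and suppose that no $U_y$ is balanced. Then a neighborhood of the compact set $\{U_y\}$ contains no balanced function. Apply Proposition \ref{Prop-degree} with $\varepsilon$ so small that, for $z\in\p\cB$, the segment from $\cM_\delta\one_{\Om_z}$ to $U_{\Theta(z)}$ lies in this neighborhood. We attach these segments to the family $\cM_\delta\one_{\Om_z}$, $z\in\cB$, along a collar of $\p\cB$. Theorem \ref{Thm-balance} gives a balanced function, and it does not lie in the collar. This proves the claim.

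Let $\delta_j\to0$. Denote by $G_j$ the sets just found, by $u_j$ their smoothings, and by $\Pi_j=\Pi_{e_j,\gamma_j}$ the corresponding maps. The functions $\tilde u_j=u_j\circ\Pi_j$ satisfy $\Lambda(\tilde u_j)=0$. By \eqref{eq-pullback} and \eqref{eq-smooth},
\begin{equation}\label{eq-final}
\E(\tilde u_j;O)+\frac1{\sqrt{\delta_j}}\int_O\tilde u_j(1-\tilde u_j)+\int_O\big(|\nabla u_j|\circ\Pi_j-|\nabla\tilde u_j|\big)\leq\frac{\E(G_j)}8+C\sqrt{\delta_j} .
\end{equation}
Along a subsequence, $\tilde u_j$ therefore converges in $L^1(O)$ to the indicator function of a set $G$, with
\[
\Lambda(G)=0,\qquad\E(G;O)\leq\frac18\liminf\E(G_j)\leq\frac\beta8 .
\]
Proposition \ref{Prop-pass} gives $\E(G;O)=\beta/8$, so that $\E(G_j)\to\beta$. By \eqref{eq-beta}, $G_j$ is not a cap for large $j$. Thus $G_j=\Om_{v_j,t_j}$, and \eqref{eq-family} gives $\W(\Si)\geq\beta$.
\end{proof}

\subsection{The Case of Equality}
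\begin{proof}[Proof of the rigidity in Theorem \ref{Thm-main}]
Conformal images of $\A_\theta$ have energy $\beta$. Conversely, let $\W(\Si)=\beta$, and keep the notation of the previous proof. By Lemma \ref{Lem-max} we may assume that $v_j\to v\in\B^3$, that $t_j\to0$, and that $\Si_v$ is minimal. We will show that $\Si_v$ is congruent to $\A_\theta$.

We may also assume that $(e_j,\gamma_j)\to(e,\gamma)$, and that the intervals on which $\gamma_j$ moves converge to a possibly degenerate interval $[\phi_-,\phi_+]$. Put $\Pi=\Pi_{e,\gamma}$. The interior of $\Si_v$ is analytic and not totally geodesic, so it meets each slice in a set of area zero. Away from $\Si_v$, the functions $u_j$ converge locally uniformly to the indicator function of $\Om_{v,0}$. Hence $G=\Pi^{-1}(\Om_{v,0})$ up to a null set, and $\Pi(\spt D\one_G)\subset\Si_v$.

By Proposition \ref{Prop-pass}, $\spt D\one_G$ contains an open piece $P$ of $\sigma(\A_\theta)$. After shrinking $P$, we may assume that it is connected and does not meet $\{\phi=\phi_\pm\}$.

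\smallskip
\noindent{\bf Case 1.} $P\subset\{\phi_-<\phi<\phi_+\}$.

On this region $\Pi$ agrees with some $R\in O(3)$. So $\Si_v$ and $R\sigma(\A_\theta)$ have an open piece in common.

\smallskip
\noindent{\bf Case 2.} $P\subset\{\phi\notin[\phi_-,\phi_+]\}$.

Here $\Pi$ is the projection along $\p_\phi$ onto a single slice. Since $\Pi(P)$ has area zero, $P$ is tangent to $\p_\phi$. After shrinking $P$ again, $\Gamma=\Pi(P)\subset\Si_v$ is an arc. For some $R\in O(3)$, the surface $R\sigma(\A_\theta)$ meets the slice orthogonally along $\Gamma$.

We claim that $\Si_v$ does so too. Otherwise, for some $x\in P$, the normal $\nu$ of $\Si_v$ at $\Pi(x)$ is not tangent to the slice. Near $\Pi(x)$ the boundaries $\p G_j$ converge smoothly to $\Si_v$, so $\nabla u_j$ lies there in a thin cone around $-\nu$. Moreover $\gamma_j$ is constant near $\phi(x)$. Hence there are $\kappa>0$ and a neighborhood $N$ of $x$ such that
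\[
|\nabla\tilde u_j|\leq(1-\kappa)\,|\nabla u_j|\circ\Pi_j\qquad\text{on }N\text{ for large }j .
\]
The last integral on the left of \eqref{eq-final} tends to zero, because $\liminf\E(\tilde u_j;O)\geq\beta/8$. It follows that $\int_N|\nabla\tilde u_j|\to0$, which contradicts $x\in\spt D\one_G$. This proves the claim. By uniqueness in the Cauchy problem for minimal surfaces, $\Si_v$ and $R\sigma(\A_\theta)$ again have an open piece in common.

\smallskip
If $c>0$, then $R\sigma\in O(3)$. The interiors of the two surfaces are connected, analytic and properly embedded in $\Sp^3_+$, so the surfaces coincide. If $c=0$, then $\Si_v$ lies in a Clifford torus which meets $\Sp^2$ orthogonally along a curve. This torus is symmetric with respect to $\Sp^2$, again by uniqueness in the Cauchy problem. So $\Si_v$ is its upper half, which is congruent to $\A_{\pi/2}$.
\end{proof}

\subsection{Applications}
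\begin{proof}[Proof of Corollary \ref{Cor-cone}]
The inequality follows from Theorem \ref{Thm-main} and \eqref{eq-W-sphere}. In the case of equality we have just shown that $\Si_v$ is congruent to $\A_\theta$ for some $v\in\B^3$. Both $\Si$ and $\Si_v$ are minimal, so the conformal factor of $\Phi_v$ has zero normal derivative along $\Si$. This means that $v\cdot\nu\equiv0$, and differentiation gives $A(v^\top)=0$. Since $A$ is invertible on a dense subset of $\Si$, we get $v^\top\equiv0$. So $v$ is parallel to every $x\in\Si$, that is, $v=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor-ball}]
For a capillary minimal surface in $\B^3$, the divergence theorem gives $2|\Si|=\sin\theta|\p\Si|$. So (1) follows from \eqref{eq-W-ball}, Theorem \ref{Thm-main} and \eqref{eq-beta}.

For $\theta\geq\frac\pi2$, \eqref{eq-beta} gives $\beta(\theta)=\beta(\pi-\theta)-4\pi\cos\theta<4\pi$. By \cite[Theorem 1.3(3)]{WXZ24}, an immersion as in (2) with $\W<4\pi$ is an embedding. Theorem \ref{Thm-main} then applies to it.
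\end{proof}

\end{document}
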